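\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Scattering for nonlinear Dirac equations]{Large data scattering for nonlinear Dirac equations on real hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the Dirac--Klein--Gordon system on the hyperbolic plane, with a massless spinor and data in the charge class, is global and scatters. No smallness, symmetry, weighted decay or sign condition is assumed, and the wave operators are bijections of the whole charge class. In every dimension $n\ge2$, we also show that bounded solutions of massless cubic Dirac equations on $\HH^n$ scatter, which is false on the Euclidean plane. The energy of these equations is indefinite and is never used. The main tools are a rigidity theorem for localized spinors in large time-dependent potentials, and a uniform bound on the scalar field derived from the flux of charge.
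\end{abstract}
\maketitle

\section{Introduction}

We study the long-time behavior of large solutions to nonlinear Dirac equations on the real hyperbolic space $\HH^n$. Our main model is the Dirac--Klein--Gordon system on $\R\times\HH^2$:
\begin{equation}\label{DKG}
\begin{cases}
(i\partial_t-D)\psi=\phi\,\beta\psi,\\
(\partial_t^2-\Delta+M^2)\phi=\pm\la\beta\psi,\psi\ra .
\end{cases}
\end{equation}
Here $D$ is the massless Dirac operator, $\beta$ is the chirality operator, $\phi$ is real, $M\ge0$, and either sign is allowed. We write $u=(\psi,\phi,\partial_t\phi)$ and
\[
\cH^s=H^s\times H^{s+1/2}\times H^{s-1/2},
\]
and denote by $W(t)$ the free flow. The space $\cH^0$ is the charge class.

Negative curvature improves the dispersion of scalar waves, see for instance \cite{Tat01,AP14}. For defocusing Schr\"odinger equations it leads to scattering for all data \cite{BCS08,IS09}, by means of a positive energy and a Morawetz inequality. For spinors, Meng, Zhang and Zhang \cite{MZZ24} obtained dispersive and global Strichartz estimates on $\HH^n$, with nonlinear problems in view. Such estimates are the usual starting point for small solutions. They do not settle the behavior of large ones, since the Dirac energy has no sign and controls no norm.

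The same obstacle is present in the Euclidean setting. On $\R^2$, the Dirac--Klein--Gordon system is locally well-posed below the charge class \cite{DFS07} and globally well-posed in it \cite{GP10}, while scattering has been obtained for small data \cite{DLMY22,BB25}. For the cubic equation, the small data theory is in \cite{BH16,BC16}. Results on large solutions are conditional on a space-time bound \cite{CH18a}, concern special families of data \cite{CH18b,CDLZ24,CHN26}, or give decay in certain regions \cite{HMM25}. We know of no earlier theorem giving scattering for all data for a Dirac--Klein--Gordon system in two or more space dimensions. Our first result is such a theorem.

\begin{theorem}\label{thmA}
Let $s\ge0$. For every $u_0\in\cH^s$, the system \eqref{DKG} has a unique global solution $u\in C(\R;\cH^s)$ with $u(0)=u_0$. There exist $u_\pm\in\cH^s$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-W(t)u_\pm\|_{\cH^s}=0 .
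\]
Moreover, the maps $u_0\mapsto u_\pm$ are bijections of $\cH^0$.
\end{theorem}

\begin{remark}
Uniqueness holds in the Bourgain spaces of Section \ref{secDKG}, and the solution is the limit of the smooth solutions with approximating data. The theorem shows that every Sobolev norm of a smooth solution stays bounded, and that there are no solitons or breathers of any size. We do not treat a spinor mass. It opens a spectral gap, and in $\R^3$ it produces solitary waves \cite{EGS96}.
\end{remark}

Our second result holds in all dimensions. Let $\psi\mapsto V(\psi)$ be a real-quadratic bundle map with Hermitian values, equivariant under $G=\mathrm{Spin}_e(n,1)$, and consider
\begin{equation}\label{NLD}
(i\partial_t-D)\psi=V(\psi)\psi .
\end{equation}
This includes $V=\pm|\psi|^2$ and the massless Soler and Thirring models.

\begin{theorem}\label{thmB}
Let $n\ge2$ and $s>n/2$. If a solution $\psi\in C([0,\infty);H^s)$ of \eqref{NLD} on $\HH^n$ is bounded in $H^s$, then $e^{itD}\psi(t)$ converges in $H^s$ as $t\to+\infty$.
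\end{theorem}

\begin{remark}
Theorem \ref{thmB} fails on $\R^2=\mathbb C$. The spinor $\sqrt6\,(1+|z|^6)^{-1}(z,\,iz^3\bar z)$ belongs to every $H^s$ and solves $D\psi=|\psi|^2\psi$; see \cite{BF20} for this family of static solutions. Thus the geometry at infinity changes the dynamics of large spinors, and not only their rate of decay.
\end{remark}

Both theorems rest on a linear rigidity statement. We call $\psi$ \emph{localized} if there are points $x(t)\in\HH^n$ such that, with $d_t=d(\cdot,x(t))$,
\begin{equation}\label{loc}
\lim_{R\to\infty}\ \sup_{t\in\R}\int_{d_t\ge R}|\psi(t)|^2=0 .
\end{equation}
The space $\ell^3H^s\supset H^s$ is defined in Section \ref{secspaces}.

\begin{theorem}\label{thmC}
Let $n\ge2$, $s>n/2$, and let $V(t,x)$ be bounded and Hermitian. Let $\psi$ be a localized solution of $(i\partial_t-D)\psi=V\psi$ on $\R\times\HH^n$, bounded in $L^2\cap\ell^3H^s$. Assume that, for some $\varepsilon>0$,
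\[
\lim_{R\to\infty}\sup_t\sup_{d_t\ge R}|V|=0,
\qquad
\sup_t\|e^{\varepsilon d_t}V\psi(t)\|_{H^1}<\infty .
\]
Then $\psi=0$.
\end{theorem}

\begin{remark}
The reduction of scattering to a rigidity theorem follows the scheme of Martel--Merle \cite{MM00} and Kenig--Merle \cite{KM06}; here the minimized quantity is the charge. Theorem \ref{thmC} is related to the unique continuation results at infinity in \cite{Maz91,SB05,AS15}, and its proof raises the rate of decay step by step as in \cite{FH82}. The null structure used in the local theory is due to D'Ancona, Foschi and Selberg \cite{DFS07}. The positivity of the charge flux through hyperboloids is familiar from small data arguments, see \cite{DLW21}; we use it to bound the scalar field of an arbitrary solution.
\end{remark}

\noindent\textbf{Organization of the paper.}
Section \ref{secprelim} contains the geometric setting and the linear decay estimates. Theorem \ref{thmC} is proved in Section \ref{secrigid}. In Section \ref{secDKG} we solve \eqref{DKG} globally, with bounds that are uniform in time. Theorems \ref{thmA} and \ref{thmB} are proved in the last section.

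We write $A\lesssim B$ for $A\le CB$, and $\la t\ra=(1+t^2)^{1/2}$. A norm without a subscript is an $L^2$ norm.

\section{Preliminaries}\label{secprelim}

\subsection{Dirac operator on hyperbolic space}
Spinors are sections of the spinor bundle. In Theorems \ref{thmB} and \ref{thmC}, a finite direct sum of spinor bundles is also allowed. Clifford multiplication $\gamma(e)$ by a unit vector is a Hermitian involution, and $D=-i\sum_j\gamma(e_j)\nabla_{e_j}$. Put
\[
P=i\partial_t-D,\qquad U(t)=e^{-itD}.
\]
If $P\psi=V\psi$ with $V$ Hermitian, then the density $\rho=|\psi|^2$ and the current $J$, defined by $J\cdot e=\la\gamma(e)\psi,\psi\ra$, satisfy
\begin{equation}\label{cons}
\partial_t\rho+\operatorname{div}J=0,\qquad |J|\le\rho .
\end{equation}
So the charge $Q=\int\rho$ is conserved, and it propagates with speed at most one. For $n=2$, the operator $\beta$ is a parallel Hermitian involution anticommuting with every $\gamma(e)$, and
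\begin{equation}\label{fierz}
\rho^2=|J|^2+\la\beta\psi,\psi\ra^2 .
\end{equation}

In horospherical coordinates $(b,y)\in\R\times\R^{n-1}$ the metric is $db^2+e^{2b}|dy|^2$, and $b$ is a Busemann function. Use the associated frame, and set $\widetilde\psi=e^{(n-1)b/2}\psi$. This identifies $L^2(\HH^n)$ with $L^2(db\,dy)$, and $-iP$ with
\begin{equation}\label{horo}
\widetilde P=\partial_t+\gamma^n\partial_b+e^{-b}\gamma'\cdot\partial_y ,
\end{equation}
where $\gamma'=(\gamma^1,\dots,\gamma^{n-1})$ and $\gamma^n=\gamma(\nabla b)$ are constant Clifford matrices. The variables $T=e^{-b}\sinh t$ and $X=e^{-b}\cosh t$ map $\R\times\HH^n$ conformally onto the wedge $X>|T|$ of Minkowski space. Since $\partial_t\pm\partial_b=e^{-b\mp t}(\partial_T\mp\partial_X)$, we have
\begin{equation}\label{rindler}
\widetilde\psi=e^{-b/2}e^{t\gamma^n/2}\Psi
\quad\Longrightarrow\quad
\widetilde P\widetilde\psi=e^{-3b/2}e^{-t\gamma^n/2}P_0\Psi ,
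\end{equation}
where $P_0=\partial_T-\gamma^n\partial_X+\gamma'\cdot\partial_y$ is a flat Dirac operator.

\subsection{Function spaces}\label{secspaces}
Let $(z_j)$ be a maximal $1$-separated subset of $\HH^n$. Choose $\chi_j\in C_c^\infty(B(z_j,2))$ with $\sum\chi_j^2=1$, and $\widetilde\chi_j\in C_c^\infty(B(z_j,4))$ equal to $1$ on $B(z_j,3)$, all with uniformly bounded derivatives. Define
\[
\|f\|_{\ell^pH^s}=\big\|(\|\chi_jf\|_{H^s})_j\big\|_{\ell^p},
\]
and similarly $\ell^p\cH^s$. The notation $\ell^pH^s(E)$ restricts the sum to $z_j\in E$.

We use the standard consequences of bounded geometry \cite[Chapter 7]{Tri92}. We have $\ell^2H^s=H^s$. Other choices of cut-offs, including $\widetilde\chi_j$ and translates under $G$, give uniformly equivalent norms. The spaces increase with $p$, satisfy the usual duality and elliptic estimates, and interpolate as retracts of $\ell^p(H^s)$.

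For $n=2$, put $\Lambda=(M^2-\Delta)^{1/2}\ge\kappa$, where $\kappa^2=M^2+1/4$. We define the scalar Sobolev norms by $\Lambda$, so that $W(t)$ is an isometry of $\cH^s$.

\subsection{Dispersive estimates}
The rate $|t|^{-1}$ in \cite{MZZ24} concerns $e^{it|D|}$. We need an integrable rate for $U(t)$, which follows from conformal flatness. The Klein--Gordon rate below is that of \cite{AP14}; we include a short proof because we also need the kernel.

\begin{proposition}\label{disp}
Let $s\in\R$, $\delta,h>0$ and $2<p<\infty$. There is $c>0$ such that
\begin{align}
\|U(t)f\|_{\ell^pH^{s}}&\lesssim e^{-c|t|}\|f\|_{\ell^{p'}H^{s+\delta}}&&(n\ge2),\label{dispU}\\
\|W(t)u\|_{\ell^p\cH^{s}}&\lesssim \la t\ra^{-3/2}\|u\|_{\ell^{p'}\cH^{s+\delta}}&&(n=2),\label{dispW}\\
\sum_{k\in\mathbb Z}\|W(kh)u\|^2_{\ell^p\cH^{s-\delta}}&\lesssim\|u\|_{\cH^s}^2&&(n=2).\label{strich}
\end{align}
The analogue of \eqref{strich} holds for $U$ in every dimension. For $n=2$ and $t>0$, the kernel of $S(t)=\Lambda^{-1}\sin t\Lambda$ at distance $r$ satisfies
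\begin{equation}\label{kernel}
|S(t,r)|\lesssim(\cosh t-\cosh r)_+^{-1/2}+\la t\ra^{-3/2}\la r\ra^{5/2}e^{-r/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f$ be supported in $B(o,2)$, and let $r=d(o,\cdot)$. The map $T\pm R=\tanh\frac{t\pm r}2$ sends $\R\times\HH^n$ conformally onto the diamond $|T|+R<1$ of Minkowski space, with factor $\Omega=(\cosh t+\cosh r)^{-1}$. By conformal covariance, $U(t)f$ corresponds to a free Minkowski spinor $\Psi$ with data supported in a fixed compact subset of the unit ball. Hence $\|\Psi\|_\infty\lesssim\|f\|_{H^n}$. The two space-time currents differ by the factor $\Omega^{n+1}$. Pairing them with $\partial_t$, whose Minkowski components are bounded, gives
\[
|U(t)f|^2\lesssim\Omega^{n-1}|\Psi|^2\lesssim e^{-|t|}\|f\|_{H^n}^2 .
\]
By $G$-invariance and commutation with $D^2$, there is $k=k(s)$ such that $U(t):\ell^1H^{s+k}\to\ell^\infty H^s$ has norm $O(e^{-|t|/2})$. Interpolate with the $H^s$ bound, giving a small weight to this estimate. The inclusions between $\ell^p$ spaces then yield \eqref{dispU}.

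Now let $n=2$, $\Lambda_0=(-\Delta-1/4)^{1/2}$ and $S_0(t)=\Lambda_0^{-1}\sin t\Lambda_0$. Solutions of $(\partial_t^2+\Lambda_0^2)\phi=0$ are $\Omega^{1/2}$ times Minkowski waves, and the kernel of $S_0(t)$ is $(2\sqrt2\pi)^{-1}(\cosh t-\cosh r)_+^{-1/2}$. Since $\|S_0(t)\|_{H^{s-1}\to H^s}\lesssim\la t\ra$, the preceding argument gives \eqref{dispU} for $\partial_tS_0$, and for $S_0$ with a gain of one derivative. The classical formula
\[
S(t)=\int_0^tJ_0\big(\kappa\sqrt{t^2-t'^2}\big)\cos(t'\Lambda_0)\,dt'
\]
becomes, after an integration by parts,
\[
S(t)=S_0(t)+\int_0^tk(t,t')S_0(t')\,dt',\qquad
k(t,t')=-\kappa t'\,\frac{J_1(\kappa\sqrt{t^2-t'^2})}{\sqrt{t^2-t'^2}} .
\]
The Bessel asymptotics and $\la t^2-t'^2\ra\gtrsim\la t\ra^2\la t'\ra^{-2}$ give
\[
|k|\lesssim t'\la t'\ra^{3/2}\la t\ra^{-3/2},\qquad
|\partial_tk|\lesssim t'\la t'\ra^{5/2}\la t\ra^{-3/2}.
\]
This proves \eqref{kernel} and the decay of $S$ and $\partial_tS$. Since $\partial_t^2S=-\Lambda^2S$, we obtain \eqref{dispW}.

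Finally, apply the $TT^*$ argument to $f\mapsto U(t)f$ and to $(f,g)\mapsto\cos(t\Lambda)f+\sin(t\Lambda)g$ on $L^2$. The kernels are $U(t-t')$ and $\cos((t-t')\Lambda)$, whose norms from $\ell^{p'}H^\delta$ to $\ell^pH^{-\delta}$ are summable. Commutation with $1+D^2$ or $\Lambda^2$, and interpolation, give \eqref{strich} at every regularity.
\end{proof}

\section{Rigidity of localized spinors}\label{secrigid}

We first show that a localized spinor moves more slowly than light. We then obtain a small rate of exponential decay, and improve it by a Carleman estimate.

\begin{lemma}\label{speed}
Let $V$ be bounded and Hermitian, and let $s>n/2$. Let $\psi\ne0$ be a localized solution of $P\psi=V\psi$, bounded in $L^2\cap\ell^3H^s$. Then there are $v\in(0,1)$ and $C$ such that
\[
d(x(t),x(t'))\le v|t-t'|+C\qquad\text{for all }t,t'.
\]
\end{lemma}

\begin{proof}
Both $\rho$ and $J$ are bounded in $\ell^{3/2}H^s\subset H^1\cap L^\infty$. By \eqref{loc}, $\int\rho^2$ is bounded below by a positive constant. Fix $t_0<t_1$, and put
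\[
f=d_{t_0},\qquad \mathcal D(t)=\int(\rho-J\cdot\nabla f)\ge0 .
\]
We have $\Delta f\ge n-1$ and $|J-\rho\nabla f|^2\le2\rho(\rho-J\cdot\nabla f)$. Hence
\[
\frac d{dt}\int\rho^2=-\int\rho^2\Delta f+2\int\nabla\rho\cdot(J-\rho\nabla f)\le-c+C\mathcal D^{1/2}\le-\frac c2+C'\mathcal D .
\]
Thus $\int_{t_0}^{t_1}\mathcal D\ge2c_1(t_1-t_0)-C$, where $c_1\in(0,Q)$ and $C$ do not depend on $t_0,t_1$.

Let $R=d(x(t_0),x(t_1))$ and $F(t)=\int\min(f,R)\rho$. Since $\rho-J\cdot\nabla f\le2\rho$,
\[
F'=\int_{f<R}J\cdot\nabla f\le Q-\tfrac12\mathcal D .
\]
By \eqref{loc}, $\omega(R):=\sup_t\int\min(d_t,R)\rho$ is $o(R)$, so $2\omega(R)\le c_1R/2+C$. Also $F(t_0)\le\omega(R)$ and $F(t_1)\ge QR-\omega(R)$. Therefore
\[
(Q-c_1/2)R\le(Q-c_1)(t_1-t_0)+C. \qedhere
\]
\end{proof}

Choose the horospherical coordinates so that $b(x(0))=0$. Then
\begin{equation}\label{bd}
b\le d_t+v|t|+C .
\end{equation}

\begin{lemma}\label{first}
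Let $\psi\neq0$ satisfy the hypotheses of Theorem \ref{thmC}, and let $0<\alpha<\min(\varepsilon,1/2)$. Then $\|e^{\alpha b}\psi(t)\|\lesssim e^{\alpha v|t|}$.
\end{lemma}

\begin{proof}
Let $\Pi^\pm=\frac12(1\pm\gamma^n)$. We claim that, for $t\ge0$ and $f$ supported in $|b-j|\le1$,
\begin{equation}\label{incoming}
\|e^{\alpha b}\Pi^\mp U(\pm t)f\|\lesssim e^{\alpha(j-t)}\|f\|_{H^1}.
\end{equation}
Let $\psi_f=U(\cdot)f$. By \eqref{rindler}, it corresponds to a solution $\Psi$ of $P_0\Psi=0$ on all of Minkowski space, whose data are extended by zero to $X\le0$. The conserved norms satisfy $\|\Psi\|=\|f\|$ and $\|\partial_X\Psi\|\lesssim e^j\|f\|_{H^1}$. The one-dimensional Sobolev inequality gives
\[
\int|\Pi^\mp\widetilde\psi_f(\pm t,b,y)|^2dy=e^{-b-t}\int|\Pi^\mp\Psi|^2dy\lesssim e^{j-b-t}\|f\|_{H^1}^2 .
\]
The left side vanishes for $b<j-1-t$. Integrating against $e^{2\alpha b}db$ proves \eqref{incoming}.

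Put $F=V\psi$. For $f\in C_c^\infty$, the function $U(t)f$ is bounded in $L^2$ and tends to zero in $L^\infty$ as $|t|\to\infty$. By \eqref{loc}, it follows that $U(t-t')\psi(t')\rightharpoonup0$ as $t'\to\pm\infty$. So both Duhamel formulas hold weakly:
\[
\psi(t)=-i\int_{-\infty}^tU(t-t')F(t')\,dt'=i\int_t^\infty U(t-t')F(t')\,dt'.
\]
Write $F=\sum_jF_j$ by a partition of unity in $b$, with $F_j$ supported in $|b-j|\le1$. By \eqref{bd} and the hypothesis,
\[
\|F_j(t')\|_{H^1}\lesssim\min\big(1,e^{-\varepsilon(j-v|t'|)}\big),
\qquad\text{so}\qquad
\sum_je^{\alpha j}\|F_j(t')\|_{H^1}\lesssim e^{\alpha v|t'|}.
\]
Use the first formula for $\Pi^-\psi$ and the second for $\Pi^+\psi$. Since $v<1$, \eqref{incoming} yields
\[
\|e^{\alpha b}\psi(t)\|\lesssim\int_\R e^{-\alpha|t-t'|}e^{\alpha v|t'|}dt'\lesssim e^{\alpha v|t|}. \qedhere
\]
\end{proof}

\begin{proposition}\label{carleman}
Let $\alpha>0$ and $0<v_1<1$. There are $C,T_0>0$ such that the weight $\Phi=b-v_1(T_0^2+t^2)^{1/2}$ satisfies, for every $\tau\ge\alpha$,
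\begin{equation}\label{carl}
\sqrt\tau\,\|e^{\tau\Phi}\psi\|_{L^2(\R\times\HH^n)}\le C\|e^{\tau\Phi}P\psi\|_{L^2(\R\times\HH^n)}
\end{equation}
whenever both norms are finite.
\end{proposition}

\begin{proof}
By cut-off and Friedrichs mollification, we may assume $\psi\in C_c^\infty$. Constants below depend on $\alpha$ and $v_1$.

\emph{Step 1: reduction to an ordinary differential system.} We first prove \eqref{carl} with $\Phi$ replaced by $b-\nu t$, uniformly for $|\nu|\le v_1$. Conjugate \eqref{horo} by the weight, and take the Fourier transform in $(t,y)$, with dual variables $(E,\xi)$, $\xi\ne0$. Put
\[
z=\tau\nu+iE,\qquad m=|\xi|e^{-b},\qquad \Gamma=-i\gamma^n\gamma'\cdot\xi/|\xi| .
\]
After multiplication by $\gamma^n$, the operator is $\partial_b-\tau-m\Gamma+z\gamma^n$. The matrix $\Gamma$ is a Hermitian involution anticommuting with $\gamma^n$, so $\gamma^n$ identifies its two eigenspaces. With $\partial=\partial_b$, we obtain
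\begin{equation}\label{ode}
(\partial-\tau-m)p+zq=f_1,\qquad(\partial-\tau+m)q+zp=f_2 .
\end{equation}
By Plancherel's theorem, it suffices to prove $\|p\|+\|q\|\lesssim\tau^{-1/2}\|f\|$ in $L^2(db)$, where $f=(f_1,f_2)$. Since $m'=-m$, eliminating $p$ gives
\begin{equation}\label{second}
Lq=zf_1-(\partial-\tau-m)f_2,\qquad L=-(\partial-\tau)^2+m^2+m+z^2 .
\end{equation}

\emph{Step 2: the second order estimate.} Put $\omega^2=\tau^2+E^2$ and $\|w\|_*=\|w'\|+\|mw\|+\omega\|w\|$. We claim that
\begin{equation}\label{Lest}
\|w\|_*\lesssim\tau^{-1/2}\|Lw\|,\qquad w\in C_c^\infty(\R).
\end{equation}
The symmetric and antisymmetric parts of $L$ are
\[
L_s=-\partial^2+m^2+m-(1-\nu^2)\tau^2-E^2,\qquad L_a=2\tau(\partial+i\nu E),
\]
and $[L_s,L_a]=2\tau(2m^2+m)$. Thus $\mathcal L=\|Lw\|$ satisfies
\[
\mathcal L^2=\|L_sw\|^2+\|L_aw\|^2+2\tau\int(2m^2+m)|w|^2 .
\]
In particular,
\[
\|w'\|\le v_1|E|\,\|w\|+\frac{\mathcal L}{2\tau},\qquad\int(m^2+m)|w|^2\le\frac{\mathcal L^2}{2\tau}.
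\]
Insert these bounds into the expression for $\la L_sw,w\ra$, whose modulus is at most $\mathcal L\|w\|$. We obtain
\[
(1-v_1^2)\,\omega^2\|w\|^2\le\frac{2\mathcal L}{\tau}\,\omega\|w\|+\frac{\mathcal L^2}{4\tau^2}+\frac{\mathcal L^2}{2\tau}.
\]
As $\tau\ge\alpha$, this proves \eqref{Lest}.

\emph{Step 3: the first order estimate.} Let $A=-\partial^2+m^2+\omega^2$, which is positive and essentially self-adjoint on $C_c^\infty(\R)$. We have
\[
\|(A-L)w\|=\|(\omega^2+\tau^2-z^2-2\tau\partial-m)w\|\lesssim\omega\|w\|_* .
\]
Hence \eqref{Lest} extends to the domain of $A$. Put $q_0=A^{-1}Lq$. Pairing $Aq_0=Lq$ with $q_0$ and using \eqref{second} gives $\|q_0\|_*\lesssim\|f\|$. Since $L(q-q_0)=(A-L)q_0$,
\[
\|q\|_*\lesssim\|f\|+\tau^{-1/2}\omega\|f\|\lesssim\tau^{-1/2}\omega\|f\| .
\]
This is the required bound for $\|q\|$. If $|E|\ge\tau$, the second equation of \eqref{ode} gives $\|p\|\lesssim\omega^{-1}(\|f\|+\|q\|_*)$. If $|E|\le\tau$, pairing the first equation with $p$ gives $\tau\|p\|\le\|f\|+2\tau\|q\|$. In both cases $\|p\|\lesssim\tau^{-1/2}\|f\|$.

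\emph{Step 4: the curved weight.} Choose a partition $\sum\zeta_k(t)^2=1$ at scale $(T_0/\tau)^{1/2}$, with $\sum|\zeta_k'|^2\lesssim\tau/T_0$. On the support of $\zeta_k$, the function $\tau\Phi$ differs by $O(1)$ from $\tau(b-\nu_kt)$ plus a constant, with $|\nu_k|\le v_1$. Applying the estimate just proved to each $\zeta_k\psi$ and summing, we get
\[
\tau\|e^{\tau\Phi}\psi\|^2\lesssim\|e^{\tau\Phi}P\psi\|^2+\frac{\tau}{T_0}\|e^{\tau\Phi}\psi\|^2 .
\]
The last term is absorbed if $T_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $\psi\ne0$. Take $v$ and $\alpha$ from the two lemmas, and $v<v_1<1$. Lemma \ref{first} gives $e^{\alpha\Phi}\psi\in L^2(\R\times\HH^n)$. By \eqref{bd}, $\sup_{\Phi\ge R}|V|\to0$ as $R\to\infty$.

Assume that $e^{\tau\Phi}\psi\in L^2$ for some $\tau\ge\alpha$. Let $\theta_N=\min(e^{\eta\Phi},N)$, so that $|[P,\theta_N]|\le2\eta\theta_N$. Applying \eqref{carl} to $\theta_N\psi$ gives
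\[
\sqrt\alpha\,\|\theta_Ne^{\tau\Phi}\psi\|\le C\Big(2\eta+\sup_{\Phi\ge R}|V|\Big)\|\theta_Ne^{\tau\Phi}\psi\|+C\|V\|_\infty e^{\eta R}\|e^{\tau\Phi}\psi\| .
\]
Fix $\eta$ small and $R$ large, independently of $\tau$ and $N$. Absorbing the first term and letting $N\to\infty$, we get $e^{(\tau+\eta)\Phi}\psi\in L^2$. So $e^{\tau\Phi}\psi\in L^2$ for arbitrarily large $\tau$. Now \eqref{carl} implies $\sqrt\tau\le C\|V\|_\infty$ for all these $\tau$, a contradiction.
\end{proof}

\section{Dirac--Klein--Gordon system on the hyperbolic plane}\label{secDKG}

In this section $n=2$. We fix
\[
\delta=10^{-3},\qquad a=\tfrac12+\tfrac1{1000},\qquad a'=\tfrac12-\tfrac1{400},
\]
so that $a+a'<1$. With $w=\phi+i\Lambda^{-1}\partial_t\phi$, the scalar equation reads
\[
(i\partial_t-\Lambda)w=\mp\Lambda^{-1}\la\beta\psi,\psi\ra .
\]
We use the Bourgain norms
\[
\|\psi\|_{\cX^{s,\theta}}=\|\la D\ra^s\la i\partial_t-D\ra^\theta\psi\|,\qquad
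\|w\|_{\cY^{s,\theta}}=\|\Lambda^{s+1/2}\la i\partial_t-\Lambda\ra^\theta w\|,
\]
and their restrictions to time intervals.

\subsection{Nonlinear smoothing}
The next lemma is a variant of the estimates in \cite{DFS07}, stated in a form that survives a conformal change.

\begin{lemma}\label{flat}
Let $K_0,L_1,L_2\ge1$. Suppose that a scalar $\Psi_0$ and spinors $\Psi_1,\Psi_2$ in $C_c^\infty(\R^{1+2})$ satisfy
\[
\|\Psi_0\|+K_0^{-1}\big(\|\Psi_0\|_{H^1(\R^{1+2})}+\|\Box\Psi_0\|\big)\le1,\qquad
\|\Psi_i\|+L_i^{-1}\|P_0\Psi_i\|\le1\quad(i=1,2).
\]
Then $\big|\int\Psi_0\la\beta\Psi_1,\Psi_2\ra\big|\lesssim K_0^{9/20}(L_1L_2)^{1/2}$.
\end{lemma}

\begin{proof}
Decompose each function into half-waves with dyadic spatial frequency $N_i\ge1$ and modulation $L_i'\ge1$. For the spinors, use the two eigenprojections of the spatial symbol. Put $N=\max_iN_i$.

The matrix $\beta$ exchanges the eigenprojections. So the symbol of the trilinear form is $O(\vartheta)$, where $\vartheta=\angle(\pm_1\xi_1,\pm_2\xi_2)$. On the support of the convolution,
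\[
\min(|\xi_1|,|\xi_2|)\,\vartheta^2\lesssim\Big|\big|{\pm_1}|\xi_1|\mp_2|\xi_2|\big|-|\xi_1-\xi_2|\Big|\lesssim L'_{\max}.
\]
Replace the Fourier transforms by their moduli. For pieces of unit $L^2$ norm, Bernstein's inequality bounds the remaining integral by $(\min_iN_i)(L'_{\min})^{1/2}$. It is also bounded by $N^{3/4}(L'_{\min}L'_{\rm med})^{1/2}$. To see this, put the two factors of lower modulation in $L^4L^\infty$ and $L^4L^2$, and use the Strichartz estimate $\|e^{it|\nabla|}f\|_{L^4L^\infty}\lesssim N^{3/4}\|f\|$ for $f$ of frequency $\lesssim N$ \cite{GV95}.

Take the geometric mean of these two bounds. Since $N\min_iN_i\lesssim N_0\min(N_1,N_2)$, the normalized interaction is
\[
O\big(N_0^{1/2}N^{-1/8}(L_0'L_1'L_2')^{1/2}\big).
\]
The pieces of $\Psi_1,\Psi_2$ have norms $\lesssim\min(1,L_i/L_i')$. Those of $\Psi_0$ have norms $\lesssim\min(1,K_0/K)$, where $K=L_0'\max(N_0,L_0')$. Also $N_0^{3/8}(L_0')^{1/2}\le K^{7/16}$. Summation therefore gives at most a constant times
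\[
(L_1L_2)^{1/2}\sum_{K\text{ dyadic}}K^{7/16}\log^3(2K)\min(1,K_0/K)\lesssim K_0^{9/20}(L_1L_2)^{1/2}. \qedhere
\]
\end{proof}

\begin{proposition}\label{bilinear}
For every $s\ge-\delta$,
\begin{align*}
\|(\operatorname{Re}w)\beta\psi\|_{\cX^{s+2\delta,-a'}}&\lesssim\|w\|_{\cY^{s,a'}}\|\psi\|_{\cX^{s,a'}},\\
\|\Lambda^{-1}\la\beta\psi_1,\psi_2\ra\|_{\cY^{s+2\delta,-a'}}&\lesssim\|\psi_1\|_{\cX^{s,a'}}\|\psi_2\|_{\cX^{s,a'}} .
\end{align*}
\end{proposition}

\begin{proof}
By duality and complex conjugation, both estimates concern $I=\iint w\la\beta\psi_1,\psi_2\ra$. Let $w,\psi_1,\psi_2$ have unit $L^2$ norm. Assume that they are spectrally localized to dyadic frequencies $\mu,\lambda_1,\lambda_2\ge1$ for $\la\Lambda\ra$ and $\la D\ra$, and to dyadic modulations $L_0,L_1,L_2\ge1$. Put $L=L_0L_1L_2$ and $\lambda=\max(\lambda_1,\lambda_2)$. We prove three bounds.

First, Bernstein's inequality in space and in time gives
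\begin{equation}\label{I1}
|I|\lesssim\mu L_{\min}^{1/2}\le\mu L^{1/6}.
\end{equation}

Second,
\begin{equation}\label{I2}
|I|\lesssim\mu^{3/2}\lambda^{-1/2}L^{1/2}.
\end{equation}
We may assume that $\lambda=\lambda_1$ is large. Write $\psi_1=D\psi'$ with $\|\psi'\|\lesssim\lambda^{-1}$. Substitute $D\psi'=i\partial_t\psi'-P\psi'$ and integrate by parts in $t$. Then substitute $i\partial_t\psi_2=D\psi_2+P\psi_2$ and integrate by parts in $x$. Since $D\beta=-\beta D$, the main term returns as $-I$, so
\[
|I|\lesssim\iint|\nabla_{t,x}w||\psi'||\psi_2|+|w||P\psi'||\psi_2|+|w||\psi'||P\psi_2|\lesssim\mu L_{\min}^{1/2}\,\frac{\mu L_{\max}}\lambda .
\]
The geometric mean with \eqref{I1} is \eqref{I2}.

Third,
\begin{equation}\label{I3}
|I|\lesssim\mu^{19/40}L^{1/2}.
\end{equation}
If $L_0\ge\mu^{21/20}$, this follows from \eqref{I1}. Otherwise, use a uniform partition of unity on $\R\times\HH^2$, and move each piece by a symmetry into a fixed compact set. There we apply \eqref{rindler}. The pairing $\la\beta\psi_1,\psi_2\ra$ changes only by a smooth scalar factor, because $e^{t\gamma^n/2}\beta e^{t\gamma^n/2}=\beta$. The operators $\partial_t^2+\Lambda^2$ and $\Box$ have proportional principal parts. Globally,
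\[
\|P\psi_i\|\lesssim L_i,\qquad\|w\|_{H^1_{t,x}}+\|(\partial_t^2+\Lambda^2)w\|\lesssim K_0:=L_0(\mu+L_0).
\]
Apply Lemma \ref{flat} to each piece, and sum the local norms by H\"older's inequality. This gives $|I|\lesssim K_0^{9/20}(L_1L_2)^{1/2}$. Since $K_0\le2\mu^{21/20}L_0$, \eqref{I3} follows.

Combine \eqref{I1}, \eqref{I2} and \eqref{I3} with weights $\frac1{100},\frac1{100},\frac{98}{100}$:
\[
|I|\lesssim\mu^{1/2}\max(\mu,\lambda)^{-1/200}L^{1/2-1/300}.
\]
Let $N$ be the frequency of the dual function, and $N'$ the larger of the other two frequencies. If $s\le0$, or if $s>0$ and $N\le N'^{\,1+\delta/s}$, the remaining Sobolev weights cost at most $\max(\mu,\lambda)^{3\delta}$. The dyadic sum then converges, since $3\delta<1/200$ and $a'>1/2-1/300$. In the remaining case, integrate by parts with $D^2$ or $\Lambda^2$. This gives $|I|\lesssim_k(N'/N)^kN'L^{1/6}$ for every $k$, which is again summable.
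\end{proof}

Recall the standard linear estimates \cite{GTV97}. On an interval of length $h\le1$, free solutions map $H^s$ into $\cX^{s,a}\subset C_tH^s$, and the Duhamel operator maps $\cX^{s,-a'}$ into $\cX^{s,a}$ with norm $O(h^{1-a-a'})$. The same holds in the $\cY$ spaces.

\begin{proposition}\label{local}
For every $K$ there is $h\in(0,1]$ such that \eqref{DKG} has a unique solution in $\cX^{-\delta,a}\times\cY^{-\delta,a}$ on $[-h,h]$ whenever $\|u_0\|_{\cH^{-\delta}}\le K$. Higher regularity persists, and the speed of propagation is at most one. For $|r|\le h$, the nonlinear part $\cN_r(u_0)=u(r)-W(r)u_0$ and its spinor component $\cN_r^\psi$ satisfy
\begin{align}
\|\cN_r(u_0)-\cN_r(u_0')\|_{\cH^\delta}&\lesssim\big(\|u_0\|_{\cH^{-\delta}}+\|u_0'\|_{\cH^{-\delta}}\big)\|u_0-u_0'\|_{\cH^{-\delta}},\label{N1}\\
\|\cN^\psi_r(u_0)\|_{H^\delta}&\lesssim\|u_0\|_{\cH^{-\delta}}\|\psi_0\|_{H^{-\delta}},\label{N2}\\
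\|\cN_r(u_0)\|_{\cH^{s+2\delta}}&\lesssim\|u_0\|_{\cH^s}^2\qquad(s\ge-\delta).\label{N3}
\end{align}
The last constant depends on $s$ and on an upper bound for $\|u_0\|_{\cH^s}$.
\end{proposition}

\begin{proof}
Proposition \ref{bilinear} with $s=-\delta$ gives a contraction, and \eqref{N1}. The first equation is linear in $\psi$, so $\|\psi\|_{\cX^{-\delta,a}}\lesssim\|\psi_0\|_{H^{-\delta}}$, and \eqref{N2} follows. The Duhamel term gains $2\delta$ derivatives at every regularity. Induction therefore gives persistence of regularity on the same interval, and \eqref{N3}. Finite speed of propagation is classical for smooth solutions, and extends by \eqref{N1}.
\end{proof}

By finite speed of propagation,
\begin{equation}\label{Nloc}
\chi_j\cN_r(u_0)=\chi_j\cN_r(\widetilde\chi_ju_0).
\end{equation}
So the flow extends to bounded sets of $\ell^\infty\cH^{-\delta}$, where it is continuous for the topology of $\cH^{-\delta}_{\rm loc}$. Moreover, \eqref{N1}--\eqref{N3} hold with $\ell^{3/2}$ norms on the left and $\ell^3$ norms on the right.

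\subsection{Uniform bounds}
Write $\phi=\phi_{\rm lin}+\phi_{\rm nl}$, where $\phi_{\rm lin}$ is the free wave with the same data as $\phi$.

\begin{lemma}\label{flux}
Let $u$ be a solution on $[0,T)$ with smooth compactly supported data. Then
\[
\sup_{0\le t<T}\|\phi_{\rm nl}(t)\|_{L^m}\le C_mQ\qquad(2<m<\infty),
\]
with $C_m$ independent of $u$ and $T$.
\end{lemma}

\begin{proof}
Put $F=|\la\beta\psi,\psi\ra|$, so that $\|F(t)\|_{L^1}\le Q$. The second term of \eqref{kernel} belongs to $L^1_tL^m_x$ and contributes $O(Q)$. To treat the first term, fix $(t_0,x_0)$ and put
\[
t'=t_0-t\ge0,\qquad r=d(x,x_0),\qquad\sigma=\cosh t'-\cosh r .
\]
For $\ell\in\mathbb Z$, let $f(\sigma)=\min((\sigma-2^\ell)_+,2^\ell)$. By \eqref{cons},
\[
-\frac d{dt}\int f(\sigma)\rho=\int f'(\sigma)\big(\rho\sinh t'+J\cdot\nabla r\,\sinh r\big).
\]
Where $\sigma>0$, \eqref{fierz} and the reverse Cauchy--Schwarz inequality bound the last bracket below by
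\[
(\sinh^2t'-\sinh^2r)^{1/2}F\ge(\sigma e^{t'}/2)^{1/2}F .
\]
Integration over $0\le t\le t_0$ gives
\begin{equation}\label{fluxest}
\iint_{2^\ell<\sigma\le2^{\ell+1}}e^{t'/2}\sigma^{-1/2}F\lesssim Q .
\end{equation}

Let $\phi_{k,\ell}(t_0,x_0)$ be the integral of $\sigma^{-1/2}F$ over the part of this region where $k\le t'<k+1$. By \eqref{fluxest}, $\|\phi_{k,\ell}(t_0)\|_\infty\lesssim Qe^{-k/2}$. The area element is $\sinh r\,dr\,d\vartheta=|d\sigma|\,d\vartheta$, so Fubini's theorem gives $\|\phi_{k,\ell}(t_0)\|_{L^1}\lesssim Q2^{\ell/2}$. Only $2^\ell\le e^{k+1}$ can occur. By interpolation,
\[
\sum_{k\ge0}\sum_\ell\|\phi_{k,\ell}(t_0)\|_{L^m}\lesssim Q\sum_{k\ge0}e^{-k/2+k/m}\lesssim Q. \qedhere
\]
\end{proof}

\begin{proposition}\label{global}
For every $u_0\in\cH^0$, the solution is global, conserves the charge, and satisfies $\sup_t\|u(t)\|_{\ell^{5/2}\cH^0}\le C(\|u_0\|_{\cH^0})$.
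\end{proposition}

\begin{proof}
We treat positive times, and first take smooth compactly supported data. Constants depend only on $\|u_0\|_{\cH^0}$. Let $I=[t_0,t_1]$ be an interval of existence of length at most $h_0\le1$. Put $\psi_j=\chi_j\psi$ and $q_j=\|\psi(t_0)\|_{L^2(B(z_j,3))}$. By \eqref{cons}, $\|\psi(t)\|_{L^2(B(z_j,2))}\le q_j$ on $I$. We have
\[
P\psi_j=\phi_{\rm lin}\beta\psi_j+\phi_{\rm nl}\beta\psi_j+[P,\chi_j]\psi .
\]
The last two terms are $O(q_j)$ in $L^\infty_tH^{-\delta}$, by Lemma \ref{flux} with $m=2/\delta$ and the Sobolev embedding. The first term is $O(\|\psi_j\|_{\cX^{-\delta,a}(I)})$ in $\cX^{-\delta,-a'}(I)$, by Proposition \ref{bilinear}. If $h_0$ is small, it is absorbed and
\[
\|\psi_j\|_{\cX^{-\delta,a}(I)}\lesssim q_j .
\]

Now $\la\beta\psi,\psi\ra=\sum_j\la\beta\psi_j,\psi_j\ra$. By Proposition \ref{bilinear}, the $j$th term, acting during $I$, produces a scalar field at time $t_1$ of norm $O(q_j^2)$ in $\cH^\delta$. This field is supported in $B(z_j,3)$. The total increment over $I$ is thus $O(Q)$ in $\ell^1\cH^\delta$.

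Sum over consecutive intervals. Since $W$ is an isometry, $\|u(t)\|_{\cH^0}\lesssim1+t$, so the solution is global. By \eqref{dispW}, $(\phi_{\rm nl},\partial_t\phi_{\rm nl})$ is bounded in $\ell^{5/2}\cH^0$ uniformly in time. The spinor and the free scalar field are bounded in $\cH^0\subset\ell^{5/2}\cH^0$. General data follow by approximation, using these bounds and \eqref{N1}.
\end{proof}

\section{Compactness and scattering}

We prove Theorems \ref{thmA} and \ref{thmB} together, for $t\to+\infty$. Negative times are treated in the same way. For \eqref{NLD}, we put $u=\psi$, $W=U$ and $\cH^\sigma=H^{s+\sigma}$, and fix $\delta\in(0,1)$ with $s-\delta>n/2$. For \eqref{DKG}, we put $V=\phi\beta$, and write $\|\psi\|_{\cH^\sigma}$ for $\|\psi\|_{H^\sigma}$.

In both cases we are given a solution $u^\circ$ that is bounded in $\ell^{5/2}\cH^0$ for $t\ge0$. All its translates under $G$ lie in one closed ball of this space. There is $h>0$ such that, on this ball, the flow on $[-h,h]$ has finite speed of propagation, is continuous in $\cH^{-\delta}_{\rm loc}$, and satisfies
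\begin{equation}\label{quad}
\begin{aligned}
\|\chi_j\cN_r(u)\|_{\cH^0}&\lesssim\|\widetilde\chi_ju\|_{\cH^{-\delta}}^2,\\
\|\chi_j\cN^\psi_r(u)\|_{\cH^0}&\lesssim\|\widetilde\chi_ju\|_{\cH^{-\delta}}\|\widetilde\chi_j\psi\|_{\cH^{-\delta}} .
\end{aligned}
\end{equation}
For \eqref{DKG}, this is Proposition \ref{local} with \eqref{Nloc}. For \eqref{NLD}, it follows from the usual local theory in $H^{s-\delta}$ and $H^s$, and from $\|V(\psi)\psi\|_{H^s}\lesssim\|\psi\|_\infty^2\|\psi\|_{H^s}$. We write $\cN=\cN_h$. Note that $\cN(u)=0$ if $\psi=0$.

\subsection{Limit solutions}
Let $\cS$ be the set of limits in $C_{\rm loc}(\R;\cH^{-\delta}_{\rm loc})$ of sequences $g_k\cdot u^\circ(t_k+\cdot)$, where $g_k\in G$ and $t_k\to+\infty$. Every such sequence has a convergent subsequence, by Rellich's theorem at the times $h\mathbb Z$ and continuity of the flow. The elements of $\cS$ are solutions on all of $\R$, with the same bounds in $\ell^{5/2}\cH^0$ and on the charge. The set $\cS$ is sequentially compact, and invariant under $G$ and time translations.

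Fix a nonzero $\chi\in C_c^\infty(\HH^n)$, and put
\[
\alpha_u(t)=\sup_{g\in G}\|\chi\,(g\cdot u)(t)\|_{\cH^{-\delta}} .
\]
This is a $G$-invariant norm of $u(t)$, equivalent to the $\ell^\infty\cH^{-\delta}$ norm. It is lower semicontinuous under the limits above.

\begin{lemma}\label{limits}
Every $u\in\cS$ satisfies
\begin{equation}\label{retarded}
u(t)=\sum_{k\ge1}W((k-1)h)\,\cN(u(t-kh)).
\end{equation}
Moreover, there are $s_0>n/2$ and $\varepsilon_0>0$ with the following properties.
\begin{enumerate}
\item[(i)] $\psi$ and $V$ are bounded in $\ell^3H^{s_0}$, the charge is conserved, and $\alpha_u$ is continuous.
\item[(ii)] If $\psi$ vanishes at one time, then $u=0$.
\item[(iii)] If $\alpha_u\le\varepsilon_0$ on some half-line $(-\infty,t_0]$, then $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t=mh+r$ with $0\le r<h$,
\begin{equation}\label{discrete}
u^\circ(t)=W(mh)u^\circ(r)+\sum_{k=1}^mW((k-1)h)\,\cN(u^\circ(t-kh)).
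\end{equation}
The set $u^\circ([0,h])$ is compact in $\cH^0$. By density and Proposition \ref{disp}, the first term tends to zero in $\ell^3\cH^{-\delta}$ as $m\to\infty$. By \eqref{quad} and Proposition \ref{disp}, the $k$th summand is $O(k^{-3/2})$ in that space. Along a convergent sequence of translates, each summand converges locally, by finite speed of propagation. This proves \eqref{retarded}.

For \eqref{NLD}, take $s_0=s$. For \eqref{DKG}, the estimates \eqref{N3} and \eqref{dispW} and the formula \eqref{retarded} turn a uniform bound in $\ell^3\cH^\sigma$ into one in $\ell^3\cH^{\sigma+\delta}$. So $u$ is bounded in all these spaces, and we take $s_0=2$. In both cases $V$ is bounded and Hermitian, so the charge is conserved. The equation bounds $\partial_tu$ in $\ell^\infty\cH^{-1}$, and interpolation shows that $\alpha_u$ is continuous. This proves (i).

If $\psi$ vanishes at one time, it vanishes identically, and then $u=0$ by \eqref{retarded}. This proves (ii).

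For (iii), let $A=\sup_{t\le t_0}\|u(t)\|_{\ell^3\cH^{-\delta}}$. Interpolation between $\ell^{5/2}$ and $\ell^\infty$ gives $A\lesssim\varepsilon_0^{1/6}$, while \eqref{retarded} gives $A\lesssim A^2$. So $A=0$ if $\varepsilon_0$ is small, and (ii) applies.
\end{proof}

\begin{lemma}\label{minimal}
If $\cS\ne\{0\}$, then $\cS$ contains a nonzero element whose spinor is localized.
\end{lemma}

\begin{proof}
Let $Q_*$ be the infimum of the charge on $\cS\setminus\{0\}$. By Lemma \ref{limits}(iii), we can translate a minimizing sequence so that $\|\chi u_k(0)\|_{\cH^{-\delta}}\ge\varepsilon_0/2$. A subsequential limit $u_*$ is nonzero, and has charge $Q_*$ by Fatou's lemma. By (ii), $Q_*>0$.

We claim that $\liminf_{t\to-\infty}\alpha_{u_*}(t)>0$. Otherwise, choose $t_k'\to-\infty$ with $\alpha_{u_*}(t_k')\to0$. By (iii) and continuity, for large $k$ there is a first time $t_k>t_k'$ at which $\alpha_{u_*}=\varepsilon_0$. Translate by $t_k$ and by suitable elements of $G$ to obtain a nonzero limit $u'\in\cS$. If $t_k-t_k'\to\infty$, then $\alpha_{u'}\le\varepsilon_0$ on $(-\infty,0]$, which contradicts (iii). If $t_k-t_k'$ has a bounded subsequence, then $u'$ vanishes at a finite time, which contradicts (ii). The claim follows.

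Hence there are $\varepsilon_1>0$, a time $t_*$, and elements $g(t)\in G$ such that
\[
\|\chi\,g(t)\cdot u_*(t)\|_{\cH^{-\delta}}\ge\varepsilon_1\qquad(t\le t_*).
\]
Every limit of $g(t_k)\cdot u_*(t_k+\cdot)$ with $t_k\le t_*$ is a nonzero element of $\cS$ of charge at most $Q_*$. By minimality, its charge equals $Q_*$. The spinors therefore converge strongly in $L^2$ at each fixed time. In particular, the closure $\mathcal K$ of $\{g(t)\cdot\psi_*(t):t\le t_*\}$ is a compact subset of $L^2\setminus\{0\}$.

Now take $t_k\to-\infty$, and let $u$ be such a limit. Each $\psi(t)$ is a strong limit of elements of $G\cdot\mathcal K$. This set is closed, because translates that leave every compact subset of $G$ tend weakly to zero. So $\psi(t)\in G\cdot\mathcal K$ for all $t\in\R$, which implies \eqref{loc}.
\end{proof}

\begin{proposition}\label{trivial}
We have $\cS=\{0\}$.
\end{proposition}

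\begin{proof}
Otherwise, take $u$ from Lemma \ref{minimal}. We verify the remaining hypotheses of Theorem \ref{thmC}. For $R\in\R$, put
\[
\eta(R)=\sup_t\|u(t)\|_{\ell^3\cH^{-\delta}(d_t\ge R)},\qquad
\Theta(R)=\sup_t\|\psi(t)\|_{\ell^3\cH^{-\delta}(d_t\ge R)} .
\]
Both functions are bounded and nonincreasing.

First, $\eta(R)\to0$ as $R\to\infty$. If not, the $\ell^{5/2}$ bound shows that the corresponding $\ell^\infty$ norm does not tend to zero. Recentering at points far from $x(t)$ then gives a nonzero element of $\cS$ whose spinor vanishes at time zero, by \eqref{loc}. This contradicts Lemma \ref{limits}(ii). By interpolation with Lemma \ref{limits}(i), it also follows that $\sup_t\sup_{d_t\ge R}|V|\to0$.

Next, consider the spinor component of \eqref{retarded}. By \eqref{dispU}, \eqref{quad}, finite speed of propagation and Lemma \ref{speed}, there are $c,C_1>0$ such that
\[
\Theta(R)\lesssim\sum_{k\ge1}e^{-ck}\,\eta(R-C_1k)\,\Theta(R-C_1k).
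\]
Let $\varepsilon=c/(2C_1)$ and $\Theta_N=\sup_Re^{\varepsilon\min(R,N)}\Theta(R)<\infty$. Shifting $R$ by $C_1k$ changes the weight by a factor of at most $e^{ck/2}$. Hence, for every $R_0$,
\[
\Theta_N\lesssim\sup_Re^{\varepsilon\min(R,N)}\eta(R)\Theta(R)\lesssim e^{\varepsilon R_0}+\eta(R_0)\Theta_N ,
\]
with constants independent of $N$ and $R_0$. Choose $R_0$ large, absorb the last term, and let $N\to\infty$. We obtain $\Theta(R)\lesssim e^{-\varepsilon R}$.

By Lemma \ref{limits}(i) and interpolation, $V\psi$ decays exponentially in $\ell^\infty L^2(d_t\ge R)$. It is also bounded in $\ell^{3/2}H^{s_0}$, with $s_0>1$. One more interpolation gives exponential decay in $\ell^2H^1(d_t\ge R)$. So $\sup_t\|e^{\varepsilon'd_t}V\psi\|_{H^1}<\infty$ for some $\varepsilon'>0$. Theorem \ref{thmC} now gives $\psi=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}
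Let $A_k=\|u^\circ(kh)\|_{\ell^3\cH^{-\delta}}$. Proposition \ref{trivial} implies $\alpha_{u^\circ}(t)\to0$. By the $\ell^{5/2}$ bound, $A_k\to0$. From \eqref{discrete}, \eqref{quad} and Proposition \ref{disp},
\[
A_k\le\|W(kh)u^\circ(0)\|_{\ell^3\cH^{-\delta}}+C\sum_{0\le j<k}(k-j)^{-3/2}A_j^2 .
\]
The first term is square summable by \eqref{strich}. Apply Young's inequality on finite ranges of $k$, and absorb the terms with large $j$, using $A_j\to0$. This gives $\sum A_k^2<\infty$. Since $\ell^{3/2}\cH^0\subset\cH^0$, \eqref{quad} yields
\[
\sum_k\sup_{0\le r\le h}\|\cN_r(u^\circ(kh))\|_{\cH^0}\lesssim\sum_kA_k^2<\infty .
\]
Therefore $W(-t)u^\circ(t)$ converges in $\cH^0$. This proves Theorem \ref{thmB}, and the scattering statement of Theorem \ref{thmA} for $s=0$.

Now consider \eqref{DKG} with $u_0\in\cH^s$, $s>0$. Suppose that $\|u^\circ(kh)\|_{\ell^3\cH^\sigma}$ is square summable for some $\sigma\in[-\delta,s-\delta]$; we know this for $\sigma=-\delta$. By \eqref{N3} and \eqref{Nloc},
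\[
\sum_k\sup_{0\le r\le h}\|\cN_r(u^\circ(kh))\|_{\ell^{3/2}\cH^{\sigma+2\delta}}<\infty .
\]
By \eqref{discrete} and Proposition \ref{disp}, square summability then holds with $\sigma$ replaced by $\min(\sigma+\delta,s-\delta)$. After finitely many steps we reach $\sigma=s-\delta$. The last display then gives scattering in $\cH^s$.

Finally, let $u_+\in\cH^0$, and consider the equations
\[
u_k=W(kh)u_+-\sum_{j\ge k}W((k-j-1)h)\,\cN(u_j),\qquad k\ge k_0 .
\]
By \eqref{N1}, \eqref{Nloc} and Proposition \ref{disp}, the right side is a contraction on a small ball of $\ell^2(\{k\ge k_0\};\ell^3\cH^{-\delta})$ when $k_0$ is large. Its fixed point takes values in $\cH^0$ and satisfies $u_{k+1}=W(h)u_k+\cN(u_k)$. By Proposition \ref{global}, it defines a global solution, and this solution scatters to $u_+$.

Conversely, take two solutions that scatter to $u_+$, and a step $h$ adapted to both. Their samples satisfy the equations above. They lie in the small ball for large $k_0$, since $\sum A_k^2<\infty$. So the two solutions coincide, and $u_0\mapsto u_+$ is a bijection of $\cH^0$. \qed

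\begin{thebibliography}{DLMY22}
\bibitem[AS15]{AS15} S. Alexakis and A. Shao, Global uniqueness theorems for linear and nonlinear waves, J. Funct. Anal. 269 (2015).
\bibitem[AP14]{AP14} J.-P. Anker and V. Pierfelice, Wave and Klein--Gordon equations on hyperbolic spaces, Anal. PDE 7 (2014).
\bibitem[BCS08]{BCS08} V. Banica, R. Carles and G. Staffilani, Scattering theory for radial nonlinear Schr\"odinger equations on hyperbolic space, Geom. Funct. Anal. 18 (2008).
\bibitem[BB25]{BB25} I. Bejenaru and V. Borges, Global well-posedness and scattering for the massive Dirac--Klein--Gordon system in two dimensions, arXiv:2501.03963.
\bibitem[BH16]{BH16} I. Bejenaru and S. Herr, The cubic Dirac equation: small initial data in $H^{1/2}(\R^2)$, Comm. Math. Phys. 343 (2016).
\bibitem[BF20]{BF20} W. Borrelli and R. L. Frank, Sharp decay estimates for critical Dirac equations, Trans. Amer. Math. Soc. 373 (2020).
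\bibitem[BC16]{BC16} N. Bournaveas and T. Candy, Global well-posedness for the massless cubic Dirac equation, Int. Math. Res. Not. (2016).
\bibitem[CDLZ24]{CDLZ24} Y. Cai, S. Dong, K. Li and J. Zhao, Large data global existence for coupled massive-massless wave-type systems, arXiv:2406.05762.
\bibitem[CH18a]{CH18a} T. Candy and S. Herr, Conditional large initial data scattering results for the Dirac--Klein--Gordon system, Forum Math. Sigma 6 (2018).
\bibitem[CH18b]{CH18b} T. Candy and S. Herr, On the Majorana condition for nonlinear Dirac systems, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem[CHN26]{CHN26} T. Candy, S. Herr and K. Nakanishi, Global existence and scattering of large solutions of the cubic Dirac equation, arXiv:2611.27672.
\bibitem[DFS07]{DFS07} P. D'Ancona, D. Foschi and S. Selberg, Local well-posedness below the charge norm for the Dirac--Klein--Gordon system in two space dimensions, J. Hyperbolic Differ. Equ. 4 (2007).
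\bibitem[DLW21]{DLW21} S. Dong, P. G. LeFloch and Z. Wyatt, Global evolution of the U(1) Higgs boson: nonlinear stability and uniform energy bounds, Ann. Henri Poincar\'e 22 (2021).
\bibitem[DLMY22]{DLMY22} S. Dong, K. Li, Y. Ma and X. Yuan, Global behavior of small data solutions for the 2D Dirac--Klein--Gordon equations, arXiv:2205.12000.
\bibitem[EGS96]{EGS96} M. J. Esteban, V. Georgiev and E. S\'er\'e, Stationary solutions of the Maxwell--Dirac and the Klein--Gordon--Dirac equations, Calc. Var. Partial Differential Equations 4 (1996).
\bibitem[FH82]{FH82} R. Froese and I. Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, Comm. Math. Phys. 87 (1982).
\bibitem[GTV97]{GTV97} J. Ginibre, Y. Tsutsumi and G. Velo, On the Cauchy problem for the Zakharov system, J. Funct. Anal. 151 (1997).
\bibitem[GV95]{GV95} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
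\bibitem[GP10]{GP10} A. Gr\"unrock and H. Pecher, Global solutions for the Dirac--Klein--Gordon system in two space dimensions, Comm. Partial Differential Equations 35 (2010).
\bibitem[HMM25]{HMM25} S. Herr, C. Maul\'en and C. Mu\~noz, Decay of solutions of nonlinear Dirac equations, arXiv:2503.05410.
\bibitem[IS09]{IS09} A. D. Ionescu and G. Staffilani, Semilinear Schr\"odinger flows on hyperbolic spaces: scattering in $H^1$, Math. Ann. 345 (2009).
\bibitem[KM06]{KM06} C. E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, Invent. Math. 166 (2006).
\bibitem[MM00]{MM00} Y. Martel and F. Merle, A Liouville theorem for the critical generalized Korteweg--de Vries equation, J. Math. Pures Appl. 79 (2000).
\bibitem[Maz91]{Maz91} R. Mazzeo, Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds, Amer. J. Math. 113 (1991).
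\bibitem[MZZ24]{MZZ24} L. Meng, H.-W. Zhang and J. Zhang, Massless Dirac equation on spinor bundles over real hyperbolic spaces, arXiv preprint (2024).
\bibitem[SB05]{SB05} A. S\'a Barreto, Radiation fields, scattering, and inverse scattering on asymptotically hyperbolic manifolds, Duke Math. J. 129 (2005).
\bibitem[Tat01]{Tat01} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation, Trans. Amer. Math. Soc. 353 (2001).
\bibitem[Tri92]{Tri92} H. Triebel, Theory of Function Spaces II, Birkh\"auser, 1992.
\end{thebibliography}

\end{document}
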